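\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{observation}{Observation}
\newtheorem{definition}{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\kk}{\mathbf k}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\dof}{dof}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Gal}{Gal}

\title{Radical Solvability, Cayley Complexity and Galois Groups of Linkages in Two Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the algebraic complexity of realizing linkages in the plane.
(1) We prove that a minimally rigid graph is generically solvable by radicals if and only if it is tree-decomposable. This settles a conjecture of Owen, previously known for planar graphs. More generally, we determine which distances in an arbitrary graph are expressible by radicals.
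(2) We deduce that low Cayley complexity and low Cayley algebraic complexity are equivalent, as conjectured by Sitharam, Wang, Sims and Gao.
(3) We show that every indecomposable assembly of rigid bodies has as its Galois group a symmetric group or a Weyl group of type $D$.
(4) We count the distinct irreducible factors of the pure condition, proving a conjecture of White and Whiteley.
(5) We describe the Galois group of every minimally rigid graph as an iterated extension of explicit powers of the groups in (3).
\end{abstract}

\maketitle

\section{Introduction}

A \emph{linkage} consists of a graph $G=(V,E)$ and a length for each edge. A \emph{realization} places the vertices in the plane so that all edges have their prescribed lengths. If $G$ is minimally rigid and the lengths are generic, there are finitely many realizations up to isometry, and one may ask for a formula for them. Tree-decomposable graphs have such a formula, since they can be assembled one triangle at a time by ruler and compass. We show that no other minimally rigid graph has one, even if roots of all orders are allowed. For the terminology of combinatorial rigidity see \cite{GSS}.

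\subsection{State of the Art and Motivation}

(a) Sitharam, Wang, Sims and Gao \cite{SWSG} study the intervals of lengths attained by a base nonedge of a 1-dof tree-decomposable linkage. Their robustness theorem, four-cycle theorem and recognition algorithm concern \emph{low Cayley complexity (LCC)}. This is a combinatorial condition that suffices for the interval endpoints to be expressible by square roots. They conjecture that it is also necessary.

(b) The obstacle is Owen's conjecture \cite{Owen} that no 3-connected minimally rigid graph is solvable by radicals. Owen and Power \cite{OP} proved it for planar graphs. Jackson and Owen \cite{JO} verified it for $K_{3,3}$ and treated all rigid planar graphs. They conjectured that a rigid 3-connected graph is solvable by radicals exactly when it is globally rigid, and reduced this to Owen's conjecture.

(c) Makhul, Schicho and Warren \cite{MSW} computed the Galois group for graphs built by repeatedly adding vertices of degree two. All these groups are 2-groups.

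(d) White and Whiteley \cite{WW} conjectured that the pure condition of a minimally rigid graph is a power of one irreducible polynomial exactly when there is no proper rigid subgraph on three or more vertices. See also \cite{Penne,MST}.

\subsection{Organization}

Section \ref{s:def} contains definitions and statements, and Section \ref{s:basic} the combinatorial preliminaries. Sections \ref{s:rad} and \ref{s:lcc} settle (b) and (a) using Theorem \ref{t:prime}, which is proved in Section \ref{s:prime}. Section \ref{s:pure} settles (d), and Section \ref{s:gal} extends (c) to all minimally rigid graphs.

\section{Basic Definitions, Contributions, Previous Work}\label{s:def}

\subsection{Basic Definitions}

\subsubsection{Fields of distances}
We use complex coordinates in which the squared distance is
\[d_{ab}=(x_a-x_b)(y_a-y_b),\]
and treat the $x_v,y_v$ as indeterminates. An element is \emph{radical} over a field if it lies in a tower of radical extensions, and \emph{QRS} if square roots suffice. A graph is \emph{radically solvable} (resp.\ \emph{QRS}) if every $d_{ab}$ is radical (resp.\ QRS) over $\Q(d_e:e\in E)$. It is equivalent to ask this of the coordinates in a standard position.

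For $S\subseteq V$ with $|S|\ge2$, let $K(S)$ be the field of complex rational functions of the points of $S$ that are invariant under direct isometries. For distinct $a,b\in S$, it is freely generated by the $2|S|-3$ nonconstant \emph{frame coordinates}
\[X_v=(x_v-x_a)/(x_b-x_a),\qquad Y_v=(y_v-y_a)(x_b-x_a).\]
Their values form the \emph{shape} of $S$. The reflection $\iota$ exchanging $x$ and $y$ acts on $K(S)$. Its fixed field $K^+(S)$ is generated by the squared distances, and has index two if $|S|\ge3$.

\subsubsection{Tree-decomposable graphs and LCC}
Minimally rigid graphs, including the single edge, are called \emph{Laman graphs}. \emph{Tree-decomposable} graphs are generated from single edges by taking unions of three graphs that pairwise meet in single, distinct vertices.

Following \cite{SWSG}, $G$ is \emph{1-dof tree-decomposable} with \emph{base nonedge} $f$ if $G+f$ is tree-decomposable. Such a graph is built in steps from the edgeless graph $G_0$ on the ends of $f$. Step $k$ forms $G_k=G_{k-1}\cup T_k\cup T_k'$. Here $T_k,T_k'$ are maximal tree-decomposable subgraphs that meet each other in a vertex $v_k$, and meet $G_{k-1}$ in distinct vertices $u_k$ and $w_k$ respectively. The \emph{extreme graphs} $\hat G(k)=G_{k-1}+u_kw_k$ are Laman, and $G$ is \emph{LCC} on $f$ if all of them are tree-decomposable. The \emph{Cayley configuration space} of a linkage is the set of lengths of $f$ in its real realizations.

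\subsubsection{Systems of bodies}
A \emph{body} is a set of at least two vertices, and a \emph{bar} is a body of size two. For a nonempty family $\cA$ of bodies put
\[\dof\cA=2\Bigl|\bigcup\cA\Bigr|-3-\sum_{B\in\cA}(2|B|-3).\]

\begin{definition}[Systems and primes]
A \emph{system} is a family $\cS$ of bodies whose nonempty subfamilies all have $\dof\ge0$. A \emph{pin} is a vertex lying in at least two bodies. A \emph{graph of $\cS$} is a union of Laman graphs $G_B$, one on each body $B$. We write $F(\cS)$ for the compositum of the fields $K(B)$. A system is
\begin{itemize}
\item \emph{loose} if every subfamily with at least two bodies has $\dof\ge1$;
\item a \emph{mechanism} if it is loose and has $\dof=1$;
\item \emph{minimal} if it has at least two bodies, has $\dof=0$, and its proper subfamilies are loose;
\item \emph{prime} if it is minimal and every vertex is a pin.
\end{itemize}
A \emph{triangle} is a minimal system of three bodies.
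\end{definition}

The following facts are immediate from the count. Two bodies of a system share at most one vertex. The bodies of a triangle meet pairwise in three distinct vertices. Mechanisms have an even number of bodies, and minimal systems an odd number. Each body of a minimal system has at least two pins, and deleting all other vertices gives a prime, its \emph{core}. \emph{Merging} a minimal subfamily, that is, replacing it by its union, turns a system into a system.

A \emph{merging sequence} $\cS_0,\dots,\cS_r$ of a Laman graph starts with $\cS_0=E$, merges one minimal subfamily at a time, and ends with $\cS_r=\{V\}$. We write $\cP_i$ for the core of the family merged at step $i$.

\subsection{Contributions}

For any graph, the vertex sets of the connected components of its rigidity matroid form a system, because these components are rigid and their ranks add \cite{JJ}. A \emph{triangle closure} of the graph is obtained from this system by merging triangles until none remains.

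\begin{theorem}[Radical solvability]\label{t:rad}
For distinct vertices $a,b$ of any graph, and any triangle closure, the following are equivalent: $d_{ab}$ is radical over $\Q(d_e:e\in E)$; it is QRS over that field; $a$ and $b$ lie in a common body of the closure. In particular:
\begin{enumerate}
\item a Laman graph is radically solvable if and only if it is QRS, if and only if it is tree-decomposable;
\item a 3-connected graph is radically solvable if and only if it is globally rigid.
\end{enumerate}
\end{theorem}

The next theorem shows that the characterizations of LCC in \cite{SWSG} describe exactly the graphs with solvable endpoints.

\begin{theorem}[LCC is an algebraic property]\label{t:lcc}
Let $G$ be 1-dof tree-decomposable with base nonedge $f$.
\begin{enumerate}
\item If $G$ is LCC on $f$, then for all rational length vectors outside a proper algebraic subset, every interval endpoint of the Cayley configuration space is QRS over $\Q$.
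\item Otherwise, there is a nonempty open set of length vectors with a dense subset of rational vectors for which the Cayley configuration space is nonempty and none of its endpoints is radical over $\Q$.
\end{enumerate}
\end{theorem}

Part (1) is the direction observed in \cite{SWSG}. Both theorems rest on the following one. Let $W(D_m)$ be the group of signed permutations of $m$ letters with an even number of sign changes.

\begin{theorem}[Galois groups of primes]\label{t:prime}
Let $\cP$ be a prime on the vertex set $P$. Let $N$ be the degree of $K(P)/F(\cP)$, and $\Gamma(\cP)$ the group of its Galois closure.
\begin{enumerate}
\item If $\cP$ is a triangle, then $\Gamma(\cP)=S_2$.
\item If some body is not a bar, then $N\ge5$ and $\Gamma(\cP)=S_N$.
\item In all other cases $N/2\ge5$ and $\Gamma(\cP)=W(D_{N/2})$.
\end{enumerate}
\end{theorem}

A placement of a Laman graph is \emph{singular} if it has a nonzero equilibrium stress, or equivalently a rank-deficient rigidity matrix. The singular placements form the zero set $\Sigma(G)$ of the \emph{pure condition} \cite{WW}.

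\begin{theorem}[Factors of the pure condition]\label{t:pure}
If a Laman graph $G$ has a merging sequence with $r$ steps, then $\Sigma(G)$ has exactly $r$ irreducible components. In particular, for $|V|\ge3$ it is irreducible if and only if $G$ has no proper rigid subgraph on three or more vertices.
\end{theorem}

Fix generic edge lengths and a merging sequence. Each complex realization gives a tuple of shapes of the bodies of $\cP_i$. Let $m_i$ be the number of tuples that occur, where a tuple is identified with the one obtained by reflecting all its members.

\begin{theorem}[Galois group of a Laman graph]\label{t:gal}
Let $\Omega_i$ be the Galois closure of $F(\cS_i)$ over $\C(d_e:e\in E)$. Then
\[\Gal(\Omega_i/\Omega_{i-1})\cong\Gamma(\cP_i)^{m_i}\qquad(1\le i\le r).\]
Thus the Galois group of the realizations of $G$ over $\C(d_e:e\in E)$ has order $\prod_i|\Gamma(\cP_i)|^{m_i}$.
\end{theorem}

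For example, the group of the triangular prism has order $2\cdot2\cdot(6!)^2$. The graph $K_{3,3}$, which has 16 realizations up to direct isometry, has group $W(D_8)$.

\subsection{Relation to Other Works}

The proof in \cite{OP} reduces planar graphs to the prism. We instead delete a pin of small degree and study the curve along which the remaining mechanism moves. Irreducibility of that curve is due to Lubbes, Makhul, Schicho and Warren \cite{LMSW}. Schicho, Tewari and Warren \cite{STW} prove a parity theorem for the genus of such curves, whereas we need a lower bound.

Several techniques are borrowed. Colouring edges by a valuation comes from Grasegger, Legersk\'y and Schicho \cite{GLS}. Exchanging one rigid subgraph for another is used in \cite{JO}. The principle that equal edge lengths force equal stresses is Connelly's \cite{Con}. Obtaining a symmetric group from double transitivity and a simple tangency is the classical method of \cite{Harris}. For graphs built from vertices of degree two, the order formula in Theorem \ref{t:gal} is that of \cite{MSW}.

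\section{Basic properties of systems}\label{s:basic}

We use these standard facts \cite{GSS}. A graph is independent exactly when its $d_e$ are algebraically independent. In an independent graph, Laman subgraphs are induced, and two of them with at least two common vertices have Laman union and intersection. Deleting an edge from a circuit leaves a Laman graph. Deleting a vertex of degree three from a Laman graph and joining a suitable pair of its neighbours gives a Laman graph. We also need the following result.

\begin{theorem}[\cite{Con,JJ,GT}, {\cite[Section 6]{JO}}]\label{t:glob}
A 3-connected redundantly rigid graph is globally rigid. In a globally rigid graph, a complex placement with the same edge lengths as a generic one has all the same distances, and every $d_{ab}$ lies in $\Q(d_e:e\in E)$.
\end{theorem}

Every graph of a system $\cS$ is independent. Indeed, the $G_B$ that share an edge with a circuit would have a rigid and dependent union, giving a subfamily with $\dof<0$. So the fields $K(B)$ are algebraically independent. Hence $F(\cS)$ is purely transcendental over $F(\cS')$ whenever $\cS'$ is obtained by discarding or shrinking bodies. Such an extension of the base field does not change Galois groups.

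\begin{lemma}[Rigid sets]\label{l:sets}
If a system contains no triangle and every pair from a set $S$ lies in a body, then $S$ lies in a body. If $\cS$ is loose and $K(S)$ is algebraic over $F(\cS)$, then $S$ lies in a body.
\end{lemma}

\begin{proof}
Let $B$ contain two vertices $a,b\in S$. If $c\in S\setminus B$, the bodies containing $ab$, $bc$ and $ca$ form a triangle. For the second claim, each pair from $S$ lies in a Laman subgraph of a graph of $\cS$. The bodies that contribute edges to it form a subfamily with $\dof=0$, so there is only one of them. Now apply the first claim.
\end{proof}

A graph of a minimal system is \emph{reduced} if no $G_B$ has a proper Laman subgraph containing all pins of $B$. Every graph of a prime is reduced.

\begin{lemma}[Reduced graphs]\label{l:red}
Let $G$ be a reduced graph of a minimal system.
\begin{enumerate}
\item Every proper Laman subgraph of $G$ lies in some $G_B$.
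\item If $\{v,w\}$ separates $G$, then one side is a Laman subgraph of some $G_B$, with at least three vertices and no pins except possibly $v,w$. So graphs of primes other than triangles are 3-connected.
\item If $G$ is 3-connected and $u$ is a pin of degree three with neighbours $a,b,c$, then $(G-u)\cup\{ab,bc,ca\}$ is globally rigid.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $J$ be a Laman subgraph lying in no $G_B$. The $G_B$ that share an edge with $J$ have Laman union, so by minimality all of them do. Suppose that a pin $z\in B\cap B'$ is not in $J$. Then $(J\cup G_B)\cap G_{B'}$ is a Laman graph in which $z$ is isolated, which is impossible. Hence each $J\cap G_B$ is Laman and contains the pins of $B$, and so $J=G$.

(2) If the sides have $n_1$ and $n_2$ vertices, then $|E|=2n_1+2n_2-7$, so one side is Laman. Apply (1).

(3) Choose the names so that $ua$ and $uc$ belong to different bodies. The system is not a triangle, as $G$ is 3-connected, so no body contains both $a$ and $c$. By (1), the circuit in $G+ac$ is all of $G+ac$. Thus $G\cup\{ab,bc,ca\}$ is globally rigid by Theorem \ref{t:glob}. Deleting $u$ preserves this, since $u$ can be reattached to any congruent copy of the triangle $abc$.
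\end{proof}

A pin of a prime is an \emph{elbow} if its bodies are two bars, a \emph{tripod} if they are three bars, and a \emph{crank} if they are one bar and one larger body. Pins of these three kinds are \emph{light}. They are exactly the pins that have degree at most three in some graph of the prime. Elbows occur only in triangles, since deleting the two bars leaves a family with $\dof=0$.

\begin{observation}[Light pins]\label{o:light}
A prime has a light pin outside any given body $B$.
\end{observation}

Indeed, the $m$ vertices outside $B$ are incident with $2m$ edges, and some of these have an end in $B$. So their degree sum is less than $4m$.

\section{Theorem \ref{t:rad}: Radical solvability implies tree-decomposability}\label{s:rad}

Here we derive Theorem \ref{t:rad} from Theorem \ref{t:prime}.

\begin{proof}[Proof of Theorem \ref{t:rad}]
First, every circuit is QRS. A 3-connected circuit is covered by Theorem \ref{t:glob}. Any other circuit is a union of two rigid graphs $H_1,H_2$ meeting in two vertices $v,w$, with each $H_i+vw$ a smaller circuit \cite{JJ}. Such a union is QRS whenever both $H_i+vw$ are \cite[Theorem 8.1(a)]{JO}.

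Two vertices in a nontrivial component of the rigidity matroid lie on a common circuit, and triangles are merged by ruler and compass. So all distances within a body of the triangle closure $\cS$ are QRS.

Conversely, suppose that $d_{ab}$ is radical but no body contains $a$ and $b$. Let $G'$ be a graph of $\cS$. Since $d_{ab}$ is radical over $F(\cS)$, the graph $G'+ab$ contains a circuit $H$. The bodies that contribute edges to $H-ab$ form a family $\cA$ with $|\cA|\ge2$ and $\dof\cA=0$. Each of them shares two vertices with $H$, and $H$ is QRS. So $K(\bigcup\cA)$ is radical over $F(\cS)$. Let $\cP$ be the core of a minimal subfamily of $\cA$. As $F(\cS)$ is purely transcendental over $F(\cP)$, the group $\Gamma(\cP)$ is solvable. But $\cP$ is not a triangle, which contradicts Theorem \ref{t:prime}.

By Lemma \ref{l:sets}, a graph is therefore radically solvable exactly when $\cS=\{V\}$. For a Laman graph the initial system is $E$, and (1) follows. In a 3-connected graph, $V$ cannot arise by merging a triangle, since two of its pins would separate the graph. So $\cS=\{V\}$ forces the rigidity matroid to be connected, and the graph is then redundantly rigid. Theorem \ref{t:glob} gives both directions of (2).
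\end{proof}

\section{Theorem \ref{t:lcc}: LCC is equivalent to low Cayley algebraic complexity}\label{s:lcc}

A realization of an extreme graph need not give an endpoint, because the intervals of different realization types overlap. We therefore choose lengths for which only one step can create endpoints.

\begin{proof}[Proof of Theorem \ref{t:lcc}]
Call step $k$ \emph{flat} in a realization if $u_k,v_k,w_k$ are collinear. For a length vector $\ell$, let $Z_k(\ell)$ be the set of lengths of $f$ in real realizations in which step $k$ is flat. If no step is flat, the length of $f$ can be varied in both directions. So every endpoint lies in some $Z_k(\ell)$.

\smallskip\noindent\textbf{Generic lengths.}
Let the entries of $\ell$ be algebraically independent, and take a realization giving $z\in Z_k(\ell)$. In it, $|u_kw_k|=|a\pm b|$, where $a=|u_kv_k|$ and $b=|v_kw_k|$ are the \emph{arm lengths}. Give $T_k$ and $T_k'$ separate Cartesian frames, with origin $v_k$ and first axis along the arm. Let $M$ be generated over $\Q$ by their free coordinates in these frames and the lengths of all other edges. These $|E|$ generators are algebraically independent, because $M$ contains all squared edge lengths. Hence $M$ is purely transcendental over
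\[M_0=\Q(\ell|_{G_{k-1}},\,a\pm b),\]
and we have a realization of $\hat G(k)$ with algebraically independent lengths. In particular $Z_k(\ell)$ is finite.

If $\hat G(k)$ is tree-decomposable, then $z$ is QRS over $M_0$. It is then QRS over $\Q(\ell)$, since $a$ and $b$ are. Conversely, if $z$ is radical over $\Q(\ell)$, then it is radical over $M$, and hence over $M_0$. As $G_{k-1}+f$ is tree-decomposable, all distances in $\hat G(k)$ are then radical over $M_0$. By Theorem \ref{t:rad}, $\hat G(k)$ is tree-decomposable.

\smallskip\noindent\textbf{Rational lengths.}
The relation $z\in Z_k(\ell)$ is semialgebraic over $\Q$. By cylindrical decomposition, the generic values above have finitely many minimal polynomials $\Phi_j(\ell,z)$, and for $\ell$ outside a proper algebraic subset every member of $Z_k(\ell)$ is a root of one of them. Outside a further proper algebraic subset, specializing $\ell$ replaces each Galois group by a subgroup. This proves (1).

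Now let $\hat G(k)$ not be tree-decomposable, so that $k>1$ and no $\Phi_j$ has solvable group. By Hilbert's irreducibility theorem \cite[Chapter 3]{Serre}, the rational $\ell$ at which all $\Phi_j$ stay irreducible with unchanged group are dense in the real topology. For these $\ell$, outside the excluded subset, no member of $Z_k(\ell)$ is radical.

\smallskip\noindent\textbf{Isolating step $k$.}
For $j\ge k$, call a nonnegative length vector on $G_j$ \emph{good} if it is realizable and no realization has a flat step other than $k$. It remains to show, by induction on $j$, that the good vectors contain a nonempty open set. One good vector suffices: the second condition is open by compactness, and a realization can be perturbed to a generic one, at which the length map is a submersion.

For $j=k$, collapse $T_k$ to a point and place $G_{k-1}\cup T_k'$ generically subject to $v_k=u_k$. In every realization of the resulting lengths, $|u_kw_k|$ is one of the finitely many arm lengths of $T_k'$. Each of these is transcendental over the lengths of $G_{k-1}$. So $G_{k-1}$ is placed generically up to isometry, and no earlier step is flat.

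For $j>k$, take a generic good vector on $G_{j-1}$, which has $n$ vertices and $2n-4$ edges, say. No realization has $u_j=w_j$, since such placements have only $2n-5$ parameters up to isometry. Choose generic realizable lengths on $T_j$ and $T_j'$. Rescale one of them so that their finite sets of arm lengths intersect, and then multiply both by a large constant. Unequal arms now differ by more than any possible $|u_jw_j|$, while equal arms always form a nondegenerate isosceles triangle. So the vector is good.
\end{proof}

\section{Theorem \ref{t:prime}: The Galois group of a prime}\label{s:prime}

Deleting a light pin from a prime leaves a mechanism, and restoring it amounts to prescribing the value of one function on the curve of that mechanism. The proof uses Lemmas \ref{l:tripod}--\ref{l:refl}, below.

\subsection{Attaching a tripod}

Let $t$ be the Gram matrix of the vectors $a-c$ and $b-c$, assumed invertible. Its \emph{sides} are the squared distances $t_{11}$, $t_{22}$ and $t_{11}+t_{22}-2t_{12}$. For a point $u=c+\mu_1(a-c)+\mu_2(b-c)$ put
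\[\gamma=d_{uc},\qquad s=\tfrac12(\gamma-d_{ua},\ \gamma-d_{ub})^T,\qquad h(t)=\tfrac12(t_{11},t_{22})^T.\]
Then $\mu=t^{-1}(s+h(t))$, and
\[\gamma=Q_t(s):=(s+h(t))^Tt^{-1}(s+h(t)),\qquad \nabla Q_t(s)=2\mu.\]
By the determinant of a quadratic polynomial in $s$ we mean that of its symmetric $3\times3$ matrix. Clearly $\det Q_t=0$. With $\Delta=t-t'$ we have
\begin{equation}\label{e:det}
\det(Q_t-Q_{t'})=\frac{\Delta_{11}\Delta_{22}(\Delta_{11}+\Delta_{22}-2\Delta_{12})}{4\det t\,\det t'}.
\end{equation}
To check this, translate $s$ so that the difference is $(s+\eta)^Tt^{-1}(s+\eta)-s^Tt'^{-1}s$, with $\eta=h(\Delta)$. Its quadratic part is $-t^{-1}\Delta t'^{-1}$, and the Schur complement of that block is $\eta^T\Delta^{-1}\eta$. So the conic $Q_t=Q_{t'}$ is smooth whenever all three sides differ.

\begin{observation}[Three vectors]\label{o:three}
If $\omega_1z_1+\omega_2z_2+\omega_3z_3=0$ with all scalars $\omega_i\ne0$, then the $\omega_i$ and the squared lengths of the vectors $z_i$ determine all inner products $\langle z_i,z_j\rangle$.
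\end{observation}

This follows by taking the squared length of $\omega_iz_i+\omega_jz_j$.

\begin{lemma}[Tripods]\label{l:tripod}
Let $\kk$ be algebraically closed of characteristic zero. Let $X$ be an irreducible $\kk$-variety with a morphism $t$ to the invertible symmetric matrices, such that no side is constant. Define $\pi:X\times\A^2\to\A^3$ by $\pi(z,s)=(s,Q_{t(z)}(s))$.
\begin{enumerate}
\item The set of $(z,z',s)$ with $\pi(z,s)=\pi(z',s)$ and $t(z)\ne t(z')$ is irreducible. If $\dim t(X)\ge2$, the generic fibre of $\pi$ is geometrically irreducible.
\item Let $X$ be a curve mapped birationally by $t$, and let a dot denote differentiation along $X$. Over an open subset of $X$, the equation $\dot Q=0$ defines an irreducible surface fibred in smooth conics. Its image under $\pi$ is a surface, over which inertia is generated by a transposition. The Galois group of $\pi$ is $S_N$, where $N=\deg\pi$.
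\item If moreover $X$ has geometric genus at least two, then $N\ge5$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The set is a hypersurface in $\{t(z)\ne t(z')\}\times\A^2$, and its fibres over $X\times X$ have dimension at most one. So every component dominates $X\times X$. By \eqref{e:det} the generic fibre is a smooth conic, and there is only one component.

If $\dim t(X)\ge2$, shrink $X$ so that $t$ is equidimensional. The locus $t(z)=t(z')$ then has codimension at least two, so it contains no component of the fibre product of $\pi$ with itself. This fibre product is therefore irreducible, which implies the claim.

(2) Letting $t'$ tend to $t$ in \eqref{e:det} shows that $\det\dot Q\ne0$. So the surface $\dot Q=0$ is reduced, irreducible and fibred in smooth conics. It dominates the $s$-plane. Otherwise the conic would be a fixed one, $g=0$, and the $Q_t$ would fill an open part of a line $Q_0+\kk g$. Then $\det Q_t=0$ would force $\det g=0$.

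Let $L$ be an algebraic closure of $\kk(s)$. Regard $z\mapsto Q_{t(z)}(s)$ as a function of degree $N$ on the smooth projective model of $X$ over $L$. By the previous paragraph, it has a critical point $z$ not defined over $\kk$, and all such critical points are simple. Let $\gamma_0\in L$ be its value at $z$. We claim that $z$ is the only critical point with this value.

Since $z$ is critical, the chain rule gives $\nabla\gamma_0=\nabla Q_{t(z)}(s)=2\mu$. The point $s$ is generic on a smooth conic over $\kk(z)$, so $\mu_1\mu_2(1-\mu_1-\mu_2)\ne0$. Apply Observation \ref{o:three} to $a-u$, $b-u$ and $c-u$. It shows that $s$, $\gamma_0$ and $\nabla\gamma_0$ determine $t(z)$, and hence $z$ among the critical points not defined over $\kk$.

At a point defined over $\kk$, the value is either $\infty$ or a polynomial $g\in\kk[s]$ of degree at most two. If $g=\gamma_0$, then $Q_{t(z)}-g$ and its gradient vanish on a smooth conic. So $Q_{t(z)}=g$, and $t(z)$ is defined over $\kk$, a contradiction. This proves the claim.

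Inertia over $\gamma_0$ is thus generated by a transposition. By (1) the group is doubly transitive, so it is $S_N$.

(3) The map $z\mapsto Q_{t(z)}$ is birational onto a curve in the affine space of quadratic polynomials. The degree of this curve is that of the least common pole divisor of the coefficients, which is $N$. A curve of degree at most four and genus at least two is a plane quartic. Our curve lies on the cubic cone $\det=0$, so if it were a plane quartic, its whole plane would lie on the cone. Then $\det$ would vanish on all direction vectors of the plane, including $Q_t-Q_{t'}$. This contradicts \eqref{e:det}.
\end{proof}

\subsection{The curve of a mechanism}

The next lemma is a form of the main result of \cite{LMSW}. Appendix \ref{s:app} gives a short proof.

\begin{lemma}[Irreducibility]\label{l:irr}
If $\cS$ is loose, then $F(\cS)$ is algebraically closed in $\C(x_v,y_v:v\in V)$.
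\end{lemma}

So a mechanism $\cM$ on $V$ has an irreducible smooth projective \emph{curve} $C$ over $\kk=\overline{F(\cM)}$, with function field $\kk\otimes_{F(\cM)}K(V)$. In a mechanism of four bodies, counting shows that each body has at least two pins, and then that the bodies form a four-cycle.

\begin{lemma}[Genus]\label{l:genus}
The curve of a mechanism with at least six bodies has genus at least two.
\end{lemma}

\begin{proof}
Fix a graph of $\cM$. It is connected, with $n$ vertices and $2n-4$ edges. Normalize $x_a=y_a=0$ and $x_b=1$ for an edge $ab$, and write $x_e,y_e$ for the coordinate differences along an edge $e$. Let $\Theta$ be the wedge product of the differentials of the remaining $2n-3$ coordinates. Define a nonzero rational differential $\tau$ on $C$ by
\[\Theta=\tau\wedge\bigwedge_e\mathrm d(d_e).\]

At a place $\nu$ of $C$, call $\nu(x_e)=-\nu(y_e)$ the \emph{level} of $e$. All edges of one body have the same level. If there is only one level, it is zero. Then $\nu$ is centred on the generic fibre of the length map, where that map is smooth, so $\tau$ is regular at $\nu$.

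Places with several levels exist, since some coordinate has a pole. At such a place choose an integer $j$, and colour edges of level at least $j$ red and the others blue, so that both colours occur. With $\rk$ the rank in the graphic matroid, put
\[\kappa=\rk(\text{red})+\rk(\text{blue})-(n-1)\ge0.\]
We claim that
\begin{equation}\label{e:ord}
\nu(\tau)\ge\kappa-1.
\end{equation}
Let $T$ and $T'$ be spanning trees of maximum and minimum total level. The $x$-part of $\Theta$ is, up to sign, the restriction to $x_b=1$ of the contraction of $\bigwedge_{e\in T}\mathrm dx_e$ with the Euler vector field. The $y$-part is $\pm\bigwedge_{e\in T'}\mathrm dy_e$. So $\Theta$ equals $\prod_Tx_e\prod_{T'}y_e$ times a sum of wedge products of logarithmic differentials. Such a sum has at most a simple pole at $\nu$. Hence $\nu(\tau)+1$ is at least the total level of $T$ minus that of $T'$. By the greedy algorithm, $T$ has $\rk(\text{red})$ red edges and $T'$ has $n-1-\rk(\text{blue})$, for every threshold $j$. The difference of total levels is therefore the sum of the values of $\kappa$ over all thresholds. This proves \eqref{e:ord}.

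Let $\cA_1,\dots,\cA_m$ be the families of bodies forming the connected components of the red graph and of the blue graph. Counting edges and vertices gives
\begin{equation}\label{e:count}
\sum_{i=1}^m(\dof\cA_i+1)=2\kappa+2,\qquad \#\{\text{vertices meeting both colours}\}=\kappa+m-1.
\end{equation}
Only single bodies have $\dof=0$, so $\kappa\ge1$. Thus $\tau$ is regular everywhere.

Suppose that $\cM$ is a counterexample with the fewest bodies. Then $C$ has genus one and $\tau$ has no zeros, so $\kappa=1$ for every colouring as above. Since $|\cM|>4$, the values of $\dof\cA_i$ are $(2,0)$, $(1,1)$ or $(1,0,0)$. In particular, at most three vertices meet both colours.

In the case $(2,0)$, two vertices $v,w$ of one body are joined by a red path and by a blue path. Then $\nu(x_v-x_w)\ge j$ and $\nu(y_v-y_w)>-j$, which contradicts $d_{vw}\in\kk^*$. In the other cases, some $\cA_i$ is a smaller mechanism with at least four bodies. By Lemma \ref{l:sets} its curve is dominated by $C$, so it has exactly four bodies.

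Let $\xi_1,\dots,\xi_4$ be the $x$-differences between consecutive pins around this four-cycle, and $\delta_i\in\kk^*$ the corresponding squared distances. Its curve is birational to the plane cubic
\[\sum_i\xi_i=0,\qquad \sum_i\delta_i\prod_{l\ne i}\xi_l=0.\]
The cubic contains no line $\xi_i=0$ and passes through $(0:1:0:-1)$. A place of $C$ over this point gives a colouring in which the four bodies alternate in colour. Then four vertices meet both colours, a contradiction.
\end{proof}

\begin{lemma}[The reflection is unramified]\label{l:refl}
Let $|V|=n\ge4$, and let $\nu$ be a valuation of $K(V)$ over $\C$. Suppose that $2n-4$ squared distances are units with algebraically independent residues. Then $\iota$ is not in the inertia group of $\nu$.
\end{lemma}

\begin{proof}
Suppose it is. Fix one of these pairs $e_0$, and let $e$ range over them. The elements $x_e/x_{e_0}$ and $y_e/y_{e_0}$ are exchanged by $\iota$ and have product $d_e/d_{e_0}$. So they are units with the same residue. These residues span a vector space of dimension at most $n-1$ that contains $1$. Hence the residues of the $d_e$ have transcendence degree at most $n-1<2n-4$.
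\end{proof}

\subsection{Restoring the pin}

Call an element of $S_N$ \emph{simple} if it is a transposition. Call an element of $W(D_{N/2})$ \emph{simple} if it has the form $(z\ z')(\iota z\ \iota z')$ with $z'\ne z,\iota z$, where $\iota$ is the change of sign. In the groups of Theorem \ref{t:prime}, the simple elements form one conjugacy class and generate the group.

\begin{proof}[Proof of Theorem \ref{t:prime}]
For a triangle, the extension adjoins the square root of Heron's polynomial. Otherwise $|\cP|\ge5$. Choose a light pin $u$, taking a crank if there is one. Deleting $u$ from its bodies and discarding singletons leaves a mechanism $\cM$ on $P-u$. Let $C$ be its curve. By Lemma \ref{l:irr}, extending the constants from $F(\cM)$ to $\kk$ preserves $N$, and it replaces $\Gamma(\cP)$ by a subgroup.

\smallskip\noindent\textbf{Case 1:} $u$ is a crank, with body $B$ and bar $uc$.

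Use frame coordinates based in $B-u$. Then $F(\cP)=F(\cM)(X_u,Y_u,d_{uc})$. The field $F(\cM)(X_c,Y_c)$ contains $K^+(P-u)$, by Lemma \ref{l:red}(3) and Theorem \ref{t:glob}. It also contains the shape of a set of three points, so it equals $K(P-u)$. Thus $(X_c,Y_c,X_cY_c)$ maps $C$ birationally to a curve on a quadric in $\A^3$. The equation
\[(X_c-X_u)(Y_c-Y_u)=d_{uc}\]
is that of a generic plane, so $N$ is the degree of this curve. The monodromy group of the generic plane section of an irreducible curve is the full symmetric group, and a general tangent plane contributes a transposition \cite[Chapter III, \S1]{ACGH}. So $\Gamma(\cP)=S_N$.

If $|\cM|\ge6$, the genus is at least two. The curve is then not a plane section of the quadric, and so $N\ge5$. If $|\cM|=4$, then $c$ lies only in the body opposite to $B-u$, because $\cP$ contains no triangle. So $c$ traces a general four-bar coupler curve. This is a sextic with triple points at the two circular points \cite{Hunt}, and it meets a general circle in $N=12-6=6$ finite points.

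\smallskip\noindent\textbf{Case 2:} there is no crank, and $u$ is a tripod with neighbours $a,b,c$.

No two of $a,b,c$ share a body, so by Lemma \ref{l:sets} no side of their Gram matrix $t$ is constant on $C$. Each of them lies in at least two bodies of $\cM$, since it is neither a crank nor an elbow. Hence $|\cM|\ge6$, and $C$ has genus at least two. We have
\[K(P)=K(P-u)(s),\qquad F(\cP)=F(\cM)(s,\gamma),\qquad F(\cM)(t)\supseteq K^+(P-u),\]
the last by Lemma \ref{l:red}(3). If some body is not a bar, then $F(\cM)(t)=K(P-u)$. So $t$ is birational on $C$, and Lemma \ref{l:tripod} gives (2).

Suppose that all bodies are bars. Then $t$ is birational on $C/\iota$. By Lemma \ref{l:refl}, the map $C\to C/\iota$ is unramified, so $C/\iota$ also has genus at least two. Lemma \ref{l:tripod} gives $N/2\ge5$, and its transposition lifts to a simple element of the group of signed permutations. By Lemma \ref{l:tripod}(1), applied to an open subset of $C$, the group is transitive on pairs $(z,z')$ with $z'\ne z,\iota z$. So it contains all simple elements, and hence $W(D_{N/2})$.

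For the reverse inclusion, write $K(P)=K^+(P)(\delta)$ with $\iota\delta=-\delta$. By Lemma \ref{l:refl}, $\delta^2$ has even order at every valuation of $K^+(P)$ over a prime divisor of the affine space of squared edge lengths. Its norm is therefore a square in $F(\cP)$. So a product of conjugates of $\delta$, one from each pair of mirror images, is fixed by $\Gamma(\cP)$. Hence every element has an even number of sign changes.
\end{proof}

\section{Theorem \ref{t:pure}: Each prime contributes one factor to the pure condition}\label{s:pure}

For a light pin $u$ of a prime $\cP$, define an irreducible hypersurface $R(u)$ in the space of placements. It is the closure of the set where the other pins are in general position and $u$ lies on the following curve:
\begin{itemize}
\item for an elbow, the line through its two neighbours;
\item for a tripod, the smooth conic $\dot Q=0$;
\item for a crank, the normal at $c$ to the path of $c$ relative to $B-u$.
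\end{itemize}
We also write $R(u)$ for its preimage in the placements of a minimal system with core $\cP$. On $R(u)$ there is a nontrivial infinitesimal motion preserving the shapes of all bodies. So $R(u)\subseteq\Sigma(G)$ for every graph $G$ of that system.

The equation of $R(u)$ involves $u$, and for a crank it also involves $c$. It cannot involve just two vertices, since $R(u)$ is irreducible and invariant under all similarities, including $\iota$. So it does not come from a single body, and \emph{a generic point of $R(u)$ is generic on each body}.

\begin{lemma}[At most one new factor]\label{l:factor}
Let $\rho(G)$ be the number of components of $\Sigma(G)$. If $G$ is a reduced graph of a minimal system, then $\rho(G)\le1+\sum_B\rho(G_B)$.
\end{lemma}

\begin{proof}
For any Laman graph, the nonconstant placements modulo translation and dilation form a projective space of dimension $|E|$. Let $U$ be its nonsingular part, and let $\sigma:U\to(\mathbb P^1)^E$ record the directions of the edges. Placements whose edges are zero or have prescribed directions form a linear space. Rotation by a right angle identifies this space, for the directions of $p$, with the infinitesimal motions of $p$. So $\sigma$ is injective, and hence an open immersion.

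Let $\lambda(G)$ be the number of prime divisors outside $\sigma(U)$. For an open subset $U$ of a smooth projective variety $Y$, the sequence
\[0\to\mathcal O(U)^*/\C^*\to\mathbb Z^{\{\text{prime divisors outside }U\}}\to\operatorname{Pic}Y\to\operatorname{Pic}U\to0\]
is exact. Comparing ranks for the two compactifications gives
\begin{equation}\label{e:pic}
\rho(G)-1=\lambda(G)-|E|.
\end{equation}

Now let $G$ be as in the statement, and let $\theta$ be a general point of a divisor outside $\sigma(U)$. The rational map $\sigma^{-1}$ is defined at $\theta$; let $p$ be its value. Some edge vector of $p$ is zero. Otherwise $\sigma$ would be defined and injective near $p$, and as its fibres are linear, $p$ would lie in $U$.

Suppose that the zero edges form $m$ connected components, and that contracting them leaves $n'$ of the $n$ vertices. There are at most $2(n-n')-m$ zero edges, and the directions of the other edges depend on at most $2n'-3$ parameters. The total is at most $|E|-m$. So $m=1$, the zero edges form a proper Laman subgraph $H$, and the divisor is the closure of the irreducible family of directions obtained by collapsing $H$. In particular $H$ determines the divisor.

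By Lemma \ref{l:red}, $H$ lies in some $G_B$. If $H\ne G_B$, then $p|_B$ is nonconstant and singular. So the divisor is the preimage of one of those counted by $\lambda(G_B)$. Therefore $\lambda(G)\le\sum_B(\lambda(G_B)+1)$. Now apply \eqref{e:pic} to $G$ and to each $G_B$.
\end{proof}

It follows that $R(u)$ \emph{does not depend on the light pin $u$}. We denote it by $R$.

\begin{observation}[Exchanging a body]\label{o:swap}
Replace $G_B$ by another Laman graph attached at the same pins. At a placement where both are nonsingular, the stresses of the old and new graphs correspond bijectively, with the same values outside the replaced part.
\end{observation}

Indeed, both graphs resolve each equilibrium load on the pins in exactly one way.

\begin{proof}[Proof of Theorem \ref{t:pure}]
A single edge has $r=\rho=0$. Otherwise $G$ is a graph of the minimal system $\cS_{r-1}$. Shrink each $G_B$ to a smallest Laman subgraph containing its pins, and call the resulting reduced graph $G'$. By Observation \ref{o:swap}, $\Sigma(G)=\Sigma(G')\cup\bigcup_B\Sigma(G_B)$. By Lemma \ref{l:factor} this equals $R\cup\bigcup_B\Sigma(G_B)$. Components from different bodies are distinct, since two bodies share at most one vertex. So $\rho(G)=1+\sum_B\rho(G_B)$, and induction gives $\rho(G)=r$.
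\end{proof}

\section{Theorem \ref{t:gal}: The Galois group of an arbitrary Laman graph}\label{s:gal}

We show that the $m_i$ conjugate assembly problems at step $i$ branch in different places. Throughout, $G$ is a graph of a minimal system with core $\cP$, and $p$ is a generic point of $R$.

The proof of Theorem \ref{t:prime} gives two facts about $R$. Its image in the space of shapes of the bodies of $\cP$ is a hypersurface, and inertia there is generated by a simple element. Since $p$ is generic on each body, the first fact shows that the squared edge lengths of $p$ form a generic point of a hypersurface $D\subset\A^E$.

Let $q$ be any placement with these lengths, over an extension field of $\C$. A stress $\omega$ of $q$ gives a relation $\sum_e\omega_e\,\mathrm d(d_e(q))=0$ among K\"ahler differentials over $\C$. Such a relation is unique up to a factor. Hence:
\begin{equation}\label{e:stress}
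\text{every stress of $q$ is a multiple of the gradient of the equation of $D$.}
\end{equation}
Also, $q$ is generic on each body up to isometry, since the lengths in each body are algebraically independent.

\begin{lemma}[Full support]\label{l:supp}
If $G$ is reduced, then a nonzero stress of $p$ is nonzero on every edge.
\end{lemma}

\begin{proof}
Suppose that $G-e$ has a nonzero stress at $p$, where $e\in G_B$. By Observation \ref{o:light}, choose a light pin $u\notin B$. By Observation \ref{o:swap}, we may replace the bodies at $u$ by graphs on their pins, so that $u$ has degree at most three. The graph remains reduced. Since $R=R(u)$, the placement is generic away from $u$. So the stress is nonzero at $u$, and $J=G-e-u$ resolves the load that $u$ exerts on its neighbours. This holds for all general positions of $u$ on its curve, with the other vertices fixed.

We claim that every pair of neighbours of $u$ lies in the closure of $G-e$ in the rigidity matroid. For an elbow this is immediate. Otherwise $J$ resolves two independent loads on the three neighbours $a,b,c$. For a tripod, use two positions of $u$, noting that the lines of action of the load meet at $u$. For a crank, the load has a nonzero force at $c$, and the rest of the body of $u$ resolves a second load along $ab$. So adding the triangle $abc$ raises the rank of $J$ by at most one. Adding $u$ then raises it by two. The resulting rank is at most $|E(J)|+3$, which is the rank of $G-e$. This proves the claim.

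Thus two edges at $u$ from different bodies lie in a Laman subgraph of $G-e$. This contradicts Lemma \ref{l:red}(1).
\end{proof}

\begin{lemma}[Uniqueness of the singular realization]\label{l:unique}
If $q$ is singular and has the same edge lengths as $p$, then $d_{ab}(q)=d_{ab}(p)$ for all pins $a,b$.
\end{lemma}

\begin{proof}
Use induction on $|V|$. By Observation \ref{o:swap}, we are done whenever some $G_B$ can be replaced by a Laman graph on a proper subset of $B$ that contains its pins and has the same edge lengths in $p$ and $q$. So assume that $G$ is reduced. By \eqref{e:stress} and Lemma \ref{l:supp}, $p$ and $q$ have a common stress $\omega$ with no zero entry. The case $G=K_3$ is trivial.

Suppose that $\{v,w\}$ separates $G$, and let $H$ be the side given by Lemma \ref{l:red}(2). Write $p_e,q_e$ for edge vectors. On $H$, the stress is in equilibrium except at $v$ and $w$. The net forces there are $\pm\alpha p_{vw}$ for $p$ and $\pm\beta q_{vw}$ for $q$. We have $\alpha\ne0$, because $p$ is generic on $H$. Summing by parts in two ways (Maxwell--Betti reciprocity) gives
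\[\alpha\,p_{vw}\otimes q_{vw}=\sum_{e\in H}\omega_e\,p_e\otimes q_e=\beta\,p_{vw}\otimes q_{vw},\]
so $\alpha=\beta$. Likewise $\alpha d_{vw}(p)=\sum_{e\in H}\omega_ed_e=\beta d_{vw}(q)$. Hence $H$ can be replaced by the edge $vw$.

Otherwise $G$ is 3-connected and has a vertex $z$ of degree three. By Observation \ref{o:three}, the distances among its neighbours agree in $p$ and $q$. If $z$ is not a pin, delete it from its body and join a suitable pair of neighbours. If $z$ is a pin, then it is light and $R=R(z)$, so $p$ is generic on $V-z$. By Lemma \ref{l:red}(3) and Theorem \ref{t:glob}, all distances on $V-z$ agree. The distances from $z$ are determined by those to its three noncollinear neighbours.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:gal}]
Bodies not merged at step $i$ contribute algebraically independent fields, so we may discard them and assume $i=r$. Put $\cA=\cS_{r-1}$, $\cP=\cP_r$, $\Gamma=\Gamma(\cP)$ and $F_0=\C(d_e:e\in E)$, and let $P$ be the set of pins. For $B\in\cA$, let $\Omega_B$ be the Galois closure of $K(B)$ over $\C(d_e:e\in G_B)$. The compositum of these fields is $\Omega_{r-1}$.

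Realizations correspond to $F_0$-embeddings $\sigma:K(V)\to\Omega_r$. They fall into $m_r$ \emph{classes}, according to their restriction to $F(\cP)$ up to $\iota$. The fields $\sigma K(P)$ in one class generate one conjugate of the Galois closure of $K(P)/F(\cP)$. These $m_r$ conjugates generate $\Omega_r$ over $\Omega_{r-1}$, so
\[\Gal(\Omega_r/\Omega_{r-1})\subseteq\Gamma^{m_r}.\]
It suffices to find an element that is simple in the factor of the identity class and trivial in all others. Indeed, $\Gal(\Omega_r/F(\cA))$ induces all of $\Gamma$ on that factor, so conjugates of the element generate the factor. The full group permutes the factors transitively.

Extend the order of vanishing along $R$ from $K(V)$ to a valuation $\nu$ of $\Omega_r$, and let $I$ be its inertia group over $F_0$. The valuation is trivial on every $\Omega_B$, so $\Omega_B$ embeds in the residue field. Hence $I$ fixes $\Omega_{r-1}$. The field $F(\cA)$ is generated over $F(\cP)$ by frame coordinates of the vertices outside $P$, and their residues are algebraically independent over the residue field of $F(\cP)$. So this extension has ramification index one, and $I$ induces a simple element on the identity class. It remains to show that $I$ fixes every $\sigma$ in the other classes.

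Normalize $x_a=y_a=0$ and $x_b=1$ for an edge $ab$, and let $x_e,y_e$ now denote the edge differences in the realization $\sigma$. We first show that they are integral at $\nu$. As before, the level $\nu(x_e)=-\nu(y_e)$ is constant on each body. Let $E_j$ be a nonempty level set, fix $e_0\in E_j$, and put
\[r_j=\rk E_{\ge j}-\rk E_{>j},\qquad r_j'=\rk E_{\le j}-\rk E_{<j}.\]
For $e\in E_j$, the residues of $x_e/x_{e_0}$ span a space of dimension at most $r_j$ that contains $1$. Those of $y_ex_{e_0}$ span a space of dimension at most $r_j'$. So the residues of the $d_e$, $e\in E_j$, have transcendence degree at most $r_j+r_j'-1$.

By Lemma \ref{l:supp}, applied to a reduced subgraph, the equation of $D$ involves an edge of every body. If there were two or more levels, each $E_j$ would omit a body, and its residues would be algebraically independent. Summing over the levels would give $2|V|-3\le2(|V|-1)-2$, which is false. So all levels are zero.

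Thus $\sigma$ reduces to a placement $q$ with the same edge lengths as $p$. If $q$ is nonsingular, it has only one lift to a solution of the length equations, and $I$ fixes $\sigma$. If $q$ is singular, Lemma \ref{l:unique} shows that the bodies of $\cP$ have the same shapes in $q$ as in $p$, up to one simultaneous reflection. Since $\nu$ is trivial on each $\Omega_B$, these equalities of residues are equalities in $\Omega_B$. So $\sigma$ lies in the identity class.
\end{proof}

\appendix

\section{Proof of Lemma \ref{l:irr} (irreducibility)}\label{s:app}

\begin{proof}
Use induction on $|V|$, allowing vertices that lie in no body. Choose a vertex $u$ of degree at most three in a graph of $\cS$. Deleting it leaves a loose system $\cS'$. By induction, the placements of $V-u$ with given generic shapes form an irreducible variety $X$ over $\overline{F(\cS')}$. We must show that the corresponding variety for $\cS$ is geometrically irreducible.

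If $u$ lies in at most one body, this variety is birational to the product of $X$ with an affine space.

If $u$ lies in two bars $ua,ub$, with squared lengths $\alpha,\beta$, we adjoin a square root of
\[\bigl(d_{ab}-(\sqrt\alpha+\sqrt\beta)^2\bigr)\bigl(d_{ab}-(\sqrt\alpha-\sqrt\beta)^2\bigr).\]
By Lemma \ref{l:sets}, $d_{ab}$ is nonconstant on $X$. As $\alpha,\beta$ are generic, the product has a simple zero and is not a square.

Suppose that $u$ lies in a bar $uc$ and a larger body $B$. The frame coordinates $X_c,Y_c$ relative to $B-u$ are algebraically independent on $X$. Otherwise, comparing transcendence degrees would show that $K(B\cup\{c\})$ is algebraic over $F(\cS)=F(\cS')(X_u,Y_u,d_{uc})$, contrary to Lemma \ref{l:sets}. By Bertini's theorem, the preimage of a generic plane under $(X_c,Y_c,X_cY_c)$ is geometrically irreducible.

Finally, suppose that $u$ lies in three bars $ua,ub,uc$. By Lemma \ref{l:sets}, no side of the Gram matrix $t$ of $a,b,c$ is constant. Also $\dim t(X)\ge2$, since otherwise $K(\{u,a,b,c\})$ would be algebraic over $F(\cS)$. Apply Lemma \ref{l:tripod}(1).
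\end{proof}

\end{document}
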